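# Infinite fields have no presentation by tree automata

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the field of real numbers is not ω-tree-automatic, settling a problem that goes back to Rabin. More generally, no infinite ring without zero divisors is interpretable in the monadic second-order logic of the infinite binary tree, even with quotients and arbitrary set parameters. The same holds for the binary tree together with its branches, for the real line, and for every countable linear order. These results follow from a linearity theorem: every interpretable function of two variables, defined on large sets and with values in an abelian group, has the form $g(x)+h(y)$ on a large grid.

## 1. Introduction

Rabin [R] proved the decidability of S2S, the monadic second-order (MSO) theory of the infinite binary tree, and deduced the decidability of many other theories by interpretation. Can Tarski's theorem on the decidability of the real field be obtained in this way? In current terminology: is $(\mathbb R,+,\cdot)$ *ω-tree-automatic*? That is, can real numbers be coded by labelled infinite trees, not necessarily uniquely, so that tree automata recognise the codes, equality, addition and multiplication?

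For the history of the problem see [AGK, AGKP]. Kartzow [K, §1] calls the existence of an automatic presentation of the real field "one of the long-standing open problems in the field of automatic structures", and calls automata on infinite trees "the last classical candidate".

### Previous results

The strongest earlier results that I know concern words and linear orders.

- No infinite integral domain is presentable by automata on finite words (Khoussainov, Nies, Rubin and Stephan [KNRS]).
- The real field is not presentable by automata on ω-words (Abu Zaid, Grädel and Kaiser [AGK]). Neither is any infinite integral domain (Abu Zaid, Grädel, Kaiser and Pakusa [AGKP]). These results allow no parameters.
- For the real field, the ω-word result also holds with a set parameter, or *advice* (Abu Zaid [A]; see also [AGR]). For arbitrary infinite fields this is recorded as open in [HW, §1.2].
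- No infinite integral domain is presentable by automata on finitely supported words of ordinal length $\alpha<\omega_1+\omega^\omega$ (Kartzow [K]). For words of infinite support and length $\alpha\ge\omega^2$, Kartzow leaves open even the case of the real field.
- Peano arithmetic is not interpretable in the monadic theory of a *short* chain, meaning a linear order that embeds neither $\omega_1$ nor its reverse (Gurevich and Shelah [GS]; see also [LS]). That proof relies on the coding of finite sets, which is unavailable in the real and complex fields.

### New results

A *base* is a partial order $(M,\preceq)$ with finitely many arbitrary unary predicates. The predicates play the role of parameters. On the binary tree, one of them can mark the left children, which makes both successor functions definable. A *labelling* is a map $M\to\{0,1\}^d$, that is, a $d$-tuple of subsets of $M$.

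An *interpretation* of a structure in a base gives, for each sort, an MSO-definable set of labellings, called *codes*, and a surjection $a\mapsto[a]$ from the codes onto that sort. The pullbacks of equality and of the graphs of the operations must be MSO-definable. The number $d$ and the finite list of defining formulas form the *scheme* of the interpretation.

Call an interpretation *admissible* if one of the following holds.

- **(T)** The base is $\{0,1\}^*$ or $\{0,1\}^{\le\omega}$ with the prefix order.
- **(C1)** The base is a short chain, for example a countable chain or $(\mathbb R,\le)$.
- **(C2)** The base is any chain, and every code is a tuple of countable sets.

Let $G$ be an abelian group and $f:X\times Y\to G$. An *additive $k$-grid* for $f$ is a product $X'\times Y'\subseteq X\times Y$ with $|X'|=|Y'|=k$ such that
$$f(x,y)-f(x',y)=f(x,y')-f(x',y')\qquad(x,x'\in X',\ y,y'\in Y').$$
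Equivalently, $f$ has the form $g(x)+h(y)$ on $X'\times Y'$.

**Theorem A.** *For every scheme and every $k\ge2$ there is an integer $N_0$ with the following property. Suppose the scheme gives an admissible interpretation of sets $X,Y$, an abelian group $(G,+)$ and a function $f:X\times Y\to G$. If $|X|,|Y|>N_0$, then $f$ has an additive $k$-grid.*

The bound does not depend on the base or on the parameters.

**Theorem B.** *A ring without zero divisors that has an admissible interpretation is finite, of size bounded in terms of the scheme alone. The ring need not be commutative, associative or unital.*

**Corollary C.**

1. *No infinite integral domain or division ring is ω-tree-automatic, even with advice. In particular, $\mathbb R$, $\mathbb C$, $\mathbb Q_p$ and $\mathbb F_p((t))$ are not.*
2. *No infinite integral domain is presentable by automata on words of any countable ordinal length, even with advice. For finitely or countably supported words, this holds for every ordinal length.*
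3. *No model of S1S, of S2S, or of the monadic theory of the real line interprets an infinite integral domain, even with parameters. Here these theories are viewed as complete two-sorted first-order theories. In particular, none of them interprets the theory of real closed fields.*

### Related work and method

Theorem A resembles a result of Hieronymi and Walsberg [HW]. They show that the "type B" expansions of $(\mathbb R,<,+)$, which include the standard structures given by Büchi automata, behave linearly because *increments must repeat*. By their Theorem E, every continuous definable function $g$ on an interval satisfies
$$g(x+\epsilon)-g(x)=g(x'+\epsilon)-g(x')$$
for some $x\ne x'$ and all small $\epsilon\ge0$. This says that $(x,\epsilon)\mapsto g(x+\epsilon)$ is additive on a grid, which is incompatible with multiplication.

Theorem A gives a similar repetition principle in a setting where the interpreted structure has no order or topology. Its proof uses Ramsey's theorem. The main new step is Lemma 1.

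We also use Shelah's composition method [S]. Our "width" is the "bouquet size" of [GS, LS], and the strategy of locating the point where an interpretation concentrates comes from those papers. The shuffling argument in Lemma 4 follows ideas of [GS] and of Kaiser, Rubin and Bárány [KRB].

## 2. Types and composition

Fix a scheme, and keep only the unary predicates that it mentions.

A *marked structure* is a possibly empty structure in the signature of the base with one extra unary predicate, its *spine*. Let $(S_i)_{i\in I}$ be marked structures indexed by a linear order. Their *sum* is their disjoint union, with the additional relations $u\preceq v$ whenever $u$ is in the spine of $S_i$, $v\in S_j$ and $i<j$. The spine of the sum is the union of the spines. Grouping consecutive summands does not change a sum.

A *decomposition* of the base $M$ is a partition $(S_i)_{i\in I}$, with a spine chosen in each piece, such that $M$ is the sum of the induced structures. Empty pieces are allowed. For $J\subseteq I$ put $S_J=\bigcup_{i\in J}S_i$. A *cut* is a decomposition into two pieces, called its *sides*. When we write a cut as $(A,B)$, the sides may be listed in either order.

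We use the following decompositions.

- A partition of a chain into consecutive convex sets is a decomposition. Each piece is its own spine.
- In case (T), let $T_v$ be the set of elements extending the finite word $v$. Then $(M\setminus T_v,T_v)$ is a cut. The spine of $M\setminus T_v$ consists of the proper prefixes of $v$.
- In case (T), let $v_0,v_1,\dots$ be the successive nodes of a branch, starting at the root. The sets $S_i=T_{v_i}\setminus T_{v_{i+1}}$, with spines $\{v_i\}$, followed by $S_\omega=\bigcap_iT_{v_i}$, form a decomposition. Here $|S_\omega|\le1$.

For a piece $S$ and a tuple $\bar a$ of labellings, the *$r$-type* $\operatorname{tp}_r(S;\bar a)$ is the set of MSO formulas of quantifier rank at most $r$ satisfied by the restriction of $\bar a$ in the marked structure $S$. We need two standard facts [S].

**(F1)** For fixed $r$ and fixed tuple length there are only finitely many $r$-types over all marked structures. The type of a tuple determines the type of any tuple obtained by deleting, permuting or repeating its entries.

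**(F2)** The $r$-type of a sum is determined by the index order and the indexed family of $r$-types of the summands.

To see (F2), play the $r$-round Ehrenfeucht–Fraïssé game for MSO summand by summand. Answer an element in the corresponding summand, and answer a set by the union of the answers to its restrictions. Relations between different summands depend only on indices and spine membership, so they are preserved.

By (F2) we may add types. We will often use the following special case.

**Replacement principle.** *If two tuples have the same $r$-type on each piece of a decomposition, then they satisfy the same formulas of rank at most $r$ in $M$.*

## 3. The exchange lemma

Fix $k\ge2$ and an interpretation of $(X,Y,G,+,f)$ with the given scheme. We choose several constants, all depending only on the scheme and $k$.

Let $\Phi(z,z',x,x',y)$ be the MSO formula saying that its arguments are codes of the appropriate sorts and that
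$$[z]-[z']=f([x],[y])-f([x'],[y]).$$
Let $r$ bound the ranks of $\Phi$ and of the formulas in the scheme. Let $c\ge1$ bound the number of $r$-types of tuples of at most five labellings. Put
$$n=c(k-1)+1.$$

Next, let $\Psi(z,x_1,\dots,x_n,y_1,\dots,y_n)$ say that its arguments are codes of the appropriate sorts and that
$$[z]=\sum_{j=1}^nf([x_j],[y_j]).$$
Let $r'$ be its rank, and let $c'$ bound the number of $r'$-types of $(2n+1)$-tuples. By the finite Ramsey theorem, choose $m$ so that every colouring of the $n$-element subsets of $\{1,\dots,m\}$ with $c'$ colours has a homogeneous set of size $2(n-1)+k$.

The order of these choices matters. The number $n$ of summands is fixed before $\Psi$ is formed, and the complexity of $\Psi$ affects only $m$.

**Lemma 1.** *Let $(S_i)_{i\in I}$ be a decomposition, and let $J\subseteq I$ be a singleton or countably infinite. Let $x_1,\dots,x_m$ be $X$-codes that agree on $S_J$, and let $y_1,\dots,y_n$ be any $Y$-codes.*

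*Then there are a set $J'\subseteq J$ with $|J'|=|J|$, $k$-element sets $E\subseteq\{1,\dots,m\}$ and $F\subseteq\{1,\dots,n\}$, and an index $j\in F$ such that:*

1. *for each $l\in F$, the labelling $y'_l$ equal to $y_l$ on $S_{J'}$ and to $y_j$ elsewhere is a $Y$-code;*
2. *for all $p,q\in E$, the element $f([x_p],[y'_l])-f([x_q],[y'_l])$ does not depend on $l\in F$.*

*Proof.* For each subset $s=\{s_1<\dots<s_n\}$ of $\{1,\dots,m\}$, choose a $G$-code $z_s$ with
$$[z_s]=\sum_{j=1}^nf([x_{s_j}],[y_j]).$$
Write $\bar x_s=(x_{s_1},\dots,x_{s_n})$ and $\bar y=(y_1,\dots,y_n)$.

*Step 1: we make many of the $z_s$ agree on part of $S_J$.* Each $i\in J$ gives a colouring
$$\chi_i(s)=\operatorname{tp}_{r'}(S_i;z_s,\bar x_s,\bar y).$$
Only finitely many colourings are possible. So there is $J_1\subseteq J$ with $|J_1|=|J|$ such that all $\chi_i$ with $i\in J_1$ coincide. Let $H$ be a homogeneous set of size $2(n-1)+k$ for this colouring. Fix an $n$-element set $s^\circ\subseteq H$, and put $z^\circ=z_{s^\circ}$.

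For each $n$-element set $s\subseteq H$, let $z'_s$ equal $z^\circ$ on $S_{J_1}$ and $z_s$ elsewhere. Let $i\in J_1$. Since the $x_p$ agree on $S_i$, the tuple $(z'_s,\bar x_s,\bar y)$ coincides on $S_i$ with $(z^\circ,\bar x_{s^\circ},\bar y)$. Its $r'$-type there is therefore $\chi_i(s^\circ)=\chi_i(s)$. On all other pieces it coincides with $(z_s,\bar x_s,\bar y)$.

By replacement, $\Psi(z'_s,\bar x_s,\bar y)$ holds. Thus $z'_s$ is a code and $[z'_s]=[z_s]$.

*Step 2: we choose $J'$, $F$ and $j$.* For $i\in J_1$ and $1\le l\le n$, put
$$t_i(l)=\operatorname{tp}_r(S_i;z^\circ,z^\circ,x_1,x_1,y_l).$$
Choose $J'\subseteq J_1$ with $|J'|=|J|$ such that all $t_i$ with $i\in J'$ are the same function $t$. This function takes at most $c$ values and $n=c(k-1)+1$. So it is constant on a $k$-element set $F$. Fix any $j\in F$.

*Step 3: we isolate the $j$-th summand.* Let $E$ be $H$ with its $n-1$ smallest and $n-1$ largest elements removed, so that $|E|=k$. For $p\in E$, let $s(p)$ consist of $p$, the $j-1$ smallest elements of $H$, and the $n-j$ largest elements of $H$. Then $p$ is the $j$-th element of $s(p)$, and the other elements do not depend on $p$.

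Let $p,q\in E$. All summands except the $j$-th cancel in $[z_{s(p)}]-[z_{s(q)}]$. Hence
$$\Phi(z'_{s(p)},z'_{s(q)},x_p,x_q,y_j)$$
holds. On each $S_i$ with $i\in J'$, this tuple has $r$-type $t(j)$.

Now replace $y_j$ by $y'_l$, where $l\in F$. The $r$-type on those pieces becomes $t(l)=t(j)$, and nothing changes on the other pieces. So $\Phi$ still holds. This means that $y'_l$ is a code and that
$$f([x_p],[y'_l])-f([x_q],[y'_l])=[z_{s(p)}]-[z_{s(q)}].$$
The right-hand side does not depend on $l$. ∎

To obtain a grid from Lemma 1, we must arrange that the $[x_p]$ are distinct and that the $[y'_l]$ are distinct. The next two sections do this. From now on, "type" means $r$-type.

## 4. Width

Assume that $X$ and $Y$ are nonempty. For $C\subseteq M$, the *width* $w_X(C)\in\{1,2,\dots,\infty\}$ is the supremum of the sizes of finite families of $X$-codes that agree outside $C$ and represent distinct elements. Define $w_Y$ in the same way.

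Width is monotone in $C$. A set with at most one point has width at most $2^d$. Also $w_X(M)=|X|$, where infinite cardinalities are read as $\infty$.

Given a cut $(A,B)$, write $a*b$ for the labelling equal to $a$ on $A$ and to $b$ on $B$.

**Lemma 2.** *Let $(A,B)$ be a cut.*

1. *Let $\mathcal F$ be a finite family of $X$-codes of distinct elements, all having the same type on $A$ and the same type on $B$. Fix $a^\circ\in\mathcal F$. Then the labellings $a^\circ*a$, for $a\in\mathcal F$, are codes, and they represent at least $|\mathcal F|/w_X(A)$ elements.*
2. *For every $C\subseteq M$,*
$$w_X(C)\le c^2\,w_X(A)\,w_X(C\setminus A).\tag{1}$$

*The same statements hold for $Y$.*

*Proof.* By replacement, $a*b$ is a code for all $a,b\in\mathcal F$. We claim that
$$a\longmapsto\big([a*a^\circ],\,[a^\circ*a]\big)$$
is injective on $\mathcal F$. Suppose $a$ and $b$ have the same image.

The pairs $(a^\circ,a^\circ)$ and $(a,a)$ have the same type on $B$. By replacement, $[a*a^\circ]=[b*a^\circ]$ therefore gives $[a]=[b*a]$. Similarly, $(a^\circ,a^\circ)$ and $(b,b)$ have the same type on $A$, so $[a^\circ*a]=[a^\circ*b]$ gives $[b*a]=[b]$. Hence $[a]=[b]$, and so $a=b$.

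The codes $a*a^\circ$ agree outside $A$, so the first coordinate takes at most $w_X(A)$ values. This proves the first assertion.

For the second, take a finite family of codes of distinct elements that agree outside $C$. Split it into at most $c^2$ classes according to the types on $A$ and on $B$. In each class, the codes $a^\circ*a$ agree outside $C\setminus A$. So each class has at most $w_X(A)\,w_X(C\setminus A)$ members. ∎

## 5. Proof of Theorem A

Put
$$N=\max(m,\ n,\ 2^d+1),\qquad N_0=c^6N^4.$$
**Throughout this section, suppose for a contradiction that $|X|,|Y|>N_0$ and that $f$ has no additive $k$-grid.**

Call $C\subseteq M$ *small* if $w_X(C)<N$ and $w_Y(C)<N$. Subsets of small sets are small, and so are sets with at most one point.

### 5.1 Cuts

**Lemma 3.** *Exactly one side of every cut is small.*

*Proof.* Let $(A,B)$ be a cut. We first show that $w_X(A)\ge N$ and $w_Y(B)\ge N$ cannot both hold.

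If they do, choose $X$-codes $x_1,\dots,x_m$ of distinct elements that agree on $B$, and $Y$-codes $y_1,\dots,y_n$ of distinct elements that agree on $A$. Apply Lemma 1 with $J$ the singleton indexing $B$. Then $y'_l=y_l$ for all $l\in F$, so we obtain an additive $k$-grid, a contradiction. The same argument applies with $A$ and $B$ exchanged.

By (1), $|X|\le c^2w_X(A)w_X(B)$, and likewise for $Y$. Since $|X|>c^2N^2$, some side, say $A$, has $w_X(A)\ge N$. Then $w_Y(B)<N$. Since $|Y|>c^2N^2$, it follows that $w_Y(A)\ge N$, and hence $w_X(B)<N$. Thus $B$ is small and $A$ is not. ∎

### 5.2 Countable limits

**Lemma 4.** *Let $(S_i)_{i\le\omega}$ be a decomposition. If $S_0\cup\dots\cup S_i$ is small for every $i<\omega$, then $\bigcup_{i<\omega}S_i$ is small.*

*Proof.* Suppose not. Then $S_\omega$ is small by Lemma 3. By (1), both widths of $M\setminus S_\omega$ are at least $N_0/(c^2N)\ge c^2N^2$. Choose a tuple $\bar a$ of $c^2N^2$ $X$-codes of distinct elements that agree on $S_\omega$. Choose a tuple $\bar b$ of $Y$-codes in the same way.

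*Step 1: homogeneous blocks.* Colour each pair $i<i'<\omega$ by the type of $(\bar a,\bar b)$ on $S_i\cup\dots\cup S_{i'-1}$. By the infinite Ramsey theorem there is a homogeneous sequence $0<i_0<i_1<\cdots$. Form the coarser decomposition
$$U_0=\bigcup_{i<i_1}S_i,\qquad U_h=\bigcup_{i_h\le i<i_{h+1}}S_i\quad(1\le h<\omega),\qquad U_\omega=S_\omega.$$
Call the sets $U_h$ with $1\le h<\omega$ *blocks*.

The tuple $(\bar a,\bar b)$ has the same type $\eta$ on every block, and $\eta+\eta=\eta$. Its type $\theta$ on $U_0$ satisfies $\theta+\eta=\theta$, because $U_0$ ends with $S_{i_0}\cup\dots\cup S_{i_1-1}$, which has type $\eta$. By (F1), the corresponding statements hold for every pair of entries of the tuple, including repeated entries.

*Step 2: normalising the codes.* At least $N^2$ entries of $\bar a$ have the same type on $U_0$ and the same type on $U_1$. These entries have the same type on every block and agree on $U_\omega$. So they have the same type on $M\setminus U_0$.

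Fix one of them, $a^\circ$, and overwrite each of them on $U_0$ by $a^\circ$. Since $U_0$ is small, Lemma 2 shows that the resulting labellings are codes representing at least $N$ elements. Choose among them codes $a_1,\dots,a_N$ of distinct elements.

These codes agree on $U_0\cup U_\omega$. For all $j,l$, the pair $(a_j,a_l)$ has

- a type $\sigma$ on $U_0$ and a type $\tau$ on $U_\omega$, both independent of $j$ and $l$;
- a type $e_{jl}$ on every block, independent of the block.

Every diagonal type $e_{jj}$ equals the type $e$ of $(a^\circ,a^\circ)$ on a block. By Step 1,
$$e+e=e,\qquad\sigma+e=\sigma.\tag{2}$$

Apply the same procedure to $\bar b$. It gives $Y$-codes $b_1,\dots,b_N$ with the corresponding properties for the same decomposition.

*Step 3: mixtures.* A *mixture* of the $a_j$ is a labelling that has their common value on $U_0\cup U_\omega$ and that agrees on each block with some $a_j$. The index $j$ may depend on the block. By replacement, every mixture is a code. Call a set of positive integers *sparse* if it is infinite and contains no two consecutive integers.

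**Claim.** *Let $j\ne l$ and let $K$ be sparse. Suppose that the mixtures $u,u'$ agree outside $U_K$, and that $u=a_j$ and $u'=a_l$ on $U_K$. Then $[u]\ne[u']$.*

The pair $(u,u')$ has type $e_{jl}$ on the blocks indexed by $K$, and type $e$ on the other blocks. Group $U_0$ with the blocks before $\min K$. Group each block indexed by $K$ with the finite, nonempty run of blocks that follows it up to the next index in $K$. By (2), the type of $(u,u')$ on $M$ is
$$\sigma+\sum_{h<\omega}(e_{jl}+e)+\tau.$$
This type depends only on $j$ and $l$. So if one such pair represents equal elements, then all such pairs do, for all sparse $K$.

Suppose this happens. Let $v$ be the mixture equal to $a_l$ on the odd blocks and to $a_j$ on the even blocks. Then $(a_j,v)$ is such a pair, with $K$ the odd positive integers. So is $(v,a_l)$, with $K$ the even positive integers. Hence $[a_j]=[v]=[a_l]$, a contradiction. This proves the Claim. The same proof applies to mixtures of the $b_j$.

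*Step 4: the grid.* For $1\le p\le m$, let $x_p$ be the mixture equal to $a_p$ on the odd blocks and to $a_1$ on the even blocks. By the Claim, the $[x_p]$ are distinct. Put $y_l=b_l$ for $1\le l\le n$.

Apply Lemma 1 to the decomposition $(U_h)_{h\le\omega}$, with $J$ the set of even positive integers. The resulting set $J'$ is sparse. The codes $y'_l$, for $l\in F$, are mixtures of $b_1,\dots,b_N$ that agree outside $U_{J'}$, and $y'_l=b_l$ on $U_{J'}$. By the Claim they represent distinct elements. Therefore
$$\{[x_p]:p\in E\}\times\{[y'_l]:l\in F\}$$
is an additive $k$-grid, a contradiction. ∎

### 5.3 Trees

Assume (T). We claim that if $M\setminus T_v$ is small, then $M\setminus T_{v0}$ or $M\setminus T_{v1}$ is small. Otherwise $T_{v0}$ and $T_{v1}$ are both small by Lemma 3. Three applications of (1) then give
$$|X|\le c^6\,w_X(M\setminus T_v)\,w_X(T_{v0})\,w_X(T_{v1})\,w_X(\{v\})\le c^6N^4=N_0,$$
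contrary to assumption.

When $v$ is the root, $M\setminus T_v$ is empty and hence small. So there is a branch $v_0,v_1,\dots$ with every $M\setminus T_{v_i}$ small. By Lemma 4, applied to the decomposition along this branch, $M\setminus\bigcap_iT_{v_i}$ is small. Its complement has at most one point, so it is small too. This contradicts Lemma 3.

### 5.4 Chains

Assume (C1) or (C2). Let $L$ be the union of all small initial segments of $M$. We show that $L$ is small.

- If $L$ is empty or has a greatest element, then it is itself one of those segments.
- If $L$ has cofinality $\omega$, choose a cofinal sequence $t_0<t_1<\cdots$ in $L$. Each $(-\infty,t_i]$ is small. Apply Lemma 4 with $S_0=(-\infty,t_0]$, $S_{i+1}=(t_i,t_{i+1}]$ and $S_\omega=M\setminus L$.
- If $L$ has uncountable cofinality, then $M$ is not short, so (C2) holds. Take finitely many codes that agree outside $L$. The points of $L$ where one of them is nonzero form a countable set, which is bounded in $L$. So the codes agree outside some small initial segment, and they represent fewer than $N$ elements.

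Reversing the order, both in the chain and in all formulas, changes neither the widths nor our constants. So the union $L^*$ of all small final segments is also small.

By Lemma 3, $L$ and $L^*$ are disjoint, since otherwise both $L$ and $M\setminus L\subseteq L^*$ would be small. The set $D=M\setminus(L\cup L^*)$ has at most one point. Indeed, if $t<t'$ were both in $D$, then neither side of the cut immediately after $t$ would be small. Two applications of (1) now give
$$|X|\le c^4\,w_X(L)\,w_X(L^*)\,w_X(D)\le c^4N^3\le N_0.$$
This contradiction completes the proof of Theorem A. ∎

## 6. Consequences

**Proof of Theorem B.** Let $R$ be the ring. Apply Theorem A with $X=Y=R$, $G=(R,+)$, $f(x,y)=xy$ and $k=2$. If $|R|>N_0$, there are $x\ne x'$ and $y\ne y'$ with $xy-x'y=xy'-x'y'$. Then $(x-x')(y-y')=0$, so $R$ has zero divisors. ∎

**Proof of Corollary C.** The existence of an accepting run is expressible in MSO, both for automata on infinite trees and for Büchi's automata on words of ordinal length. An advice is a finite tuple of unary predicates. So the presentations in parts 1 and 2 are interpretations of kind (T), (C1) or (C2). In the last case, code the blank letter by the zero label. Theorem B gives both parts.

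For part 3, let $M$ be $\omega$, the binary tree or the real line, and let $\mathfrak M$ be the associated two-sorted structure of points and sets. A first-order interpretation in $\mathfrak M$ is an admissible interpretation: replace points by singletons and parameters by predicates.

Fix formulas for an interpretation of a ring, with variables for the parameters, and let $N_0$ be the bound from Theorem B. The statement

> for all values of the parameters, if these formulas interpret a ring without zero divisors, then that ring has at most $N_0$ elements

is a single first-order sentence. It is true in $\mathfrak M$, and hence in every model of the theory of $\mathfrak M$. ∎

Every model of Peano arithmetic interprets an infinite integral domain. So case (C1) of Theorem B also contains the Gurevich–Shelah theorem quoted in the introduction.

**Borel quantifiers.** Theorems A and B also hold for $\{0,1\}^{\le\omega}$ when all predicates, labellings and quantified sets are required to be Borel. This is the logic of Shelah's decidability conjecture, studied in [BCMP]. The proof is unchanged. Every decomposition used has countably many pieces, all Borel. Hence the unions taken in the proof of (F2), and all the labellings we construct, are Borel.

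**Limits of the results.** The hypothesis on zero divisors is needed, since the Boolean ring $\mathcal P(\mathbb N)$ is interpretable in S1S.

Some restriction on chains is also needed. Relative to a large cardinal, it is consistent that the monadic theory of $\omega_2$ interprets the full second-order theory of $\omega_2$ ([GMS]; see the introduction of [LS]). We make no claim about automata on words with uncountable support.
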